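# Iterated Perturbation and Filtering: Minimax Rates under Convex Constraints Beyond the Euclidean Loss

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider estimating a $d$-dimensional linear function of a parameter in a known convex set, with error measured in an arbitrary norm. General formulas for the minimax rate exist when $d=1$ and when the loss is the metric induced by the data. Neykov (2023) asked for the rate in the Gaussian sequence model under other losses, such as $\ell_p$. We show that for every convex set, every design and every norm, the minimax risk equals Fano's local packing bound up to a factor $O(\log^{3/2}d)$. For symmetric sets the factor is $O(\log d)$, which is sharp. For every finite $p\neq2$, a power of $\log d$ is unavoidable. The proof iterates two steps that resemble the perturbation-and-filtering scheme of Zheng, Bonvini and Guo (2025): (i) form a list of perturbed estimates, one of which behaves like an oracle, and (ii) filter the list around the unperturbed estimate and merge what remains. The method also covers independent sampling from any convex family of densities.

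## 1 Introduction

Many statistical problems ask for a linear function of a parameter that obeys a convex constraint. Examples include shape-constrained regression, linear inverse problems, deconvolution and simultaneous inference on many contrasts. The usual lower bound for the risk comes from Fano's inequality. One exhibits many parameters that generate similar data and are far apart in the loss.

This bound is known to be sharp in two general situations. In the first, the loss is essentially the metric in which the data separate parameters (Le Cam, 1973; Birgé, 1983; Yang and Barron, 1999). For the Gaussian sequence model, Neykov (2023) obtained the rate in Euclidean loss over every convex set. In the second, the target is a scalar, and two parameters suffice (Ibragimov and Khasminskii, 1985; Donoho and Liu, 1991; Donoho, 1994).

Other problems have been solved one family at a time, each with its own estimator. Neykov (2023, Section 6) poses the extension to losses such as $\ell_p$ as an open question and identifies the upper bound as the obstacle. We know of no earlier result that determines the rate for all convex sets and all norms within less than a power of the dimension. Appendix A reviews the closest work.

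We answer the question up to logarithmic factors, and show that such factors must appear. Our argument has a parallel in the Perturbed DML method of Zheng, Bonvini and Guo (2025). They generate $M$ perturbed estimates, one of which, with an unknown index $m^*$, is close to an oracle. They then discard the estimates far from the unperturbed one and take a union over the rest. We regard $m^*$ as $\log M$ nats of side information. This yields a filtering radius valid in every convex model, and allows our filtering step to be repeated until a single estimate is left.

### 1.1 Results and Contributions

Let $\delta^*$ be the best local packing bound, defined in Section 2, and let $\mathcal R$ be the minimax risk. Theorem 1 shows that in every Gaussian linear model with a convex constraint and a $d$-dimensional target,
$$\delta^*\lesssim\mathcal R\lesssim \log^{3/2}(2d)\,\delta^*.$$
The exponent drops to one when the constraint is symmetric. For the sup-norm, $\log d$ is replaced by $\log\log d$. Corollary 2 gives sub-Gaussian tails, and hence the same rates for every power of the loss.

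Theorem 3 shows that the Euclidean case is exceptional. For every finite $p\ne2$, the ratio $\mathcal R/\delta^*$ in $\ell_p$ loss can be as large as $(\log d)^{1/p}$. In particular, the bound for symmetric constraints cannot be improved.

Theorem 4 treats $n$ independent observations from a convex family of densities. The local packing bound is then sharp up to a factor that grows more slowly than every power of $d\log n$. The factor is $O(\log^2(2d))$ when the densities are bounded by a constant multiple of one member of the family.

## 2 Convex Models and Estimation Challenges

Let $K$ be a nonempty convex set, $T:K\to\mathbb R^d$ an affine map, and $\|\cdot\|$ a norm on $\mathbb R^d$. We write $|\cdot|$ for the Euclidean norm. The minimax risk is
$$\mathcal R=\inf_{\hat T}\sup_{\theta\in K}\mathbb E_\theta\|\hat T-T(\theta)\|.$$
We study two models, each with a divergence $D$.

**(G)** Here $K\subset\mathbb R^q$ and $Y=A\theta+\xi$, where $A$ is a known matrix and $\xi\sim N(0,I_n)$. Set $D(x,c)=|A(x-c)|^2$. The sequence model with noise level $\sigma$ has $A=I/\sigma$ and $T$ equal to the identity.

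**(I)** Here $K$ is a set of densities with respect to a $\sigma$-finite measure, and $X_1,\dots,X_n$ are independent with density $\theta$. Set $D(x,c)=n\,\mathrm{KL}(x\|c)$.

For integers $j\ge0$ and $r>0$, put $M_j=2^{2^j}$ and
$$\delta_j(r)=\sup\Big\{\min_{i\ne i'}\|T(x_i)-T(x_{i'})\|:\ c,x_1,\dots,x_{M_j}\in K,\ \max_i D(x_i,c)\le r\Big\}.\tag{1}$$
This is the largest separation in loss of $M_j$ parameters that lie in one divergence ball. Define
$$\delta_j=\delta_j(2^j),\qquad \delta^*=\sup_{j\ge0}\delta_j .$$
Thus $\delta_0$ is Le Cam's two-point modulus, and $\delta_j$ is what Fano's inequality gives with $M_j$ points. Shrinking the $x_i$ toward $c$ shows that for $\lambda\ge1$,
$$\delta_j(\lambda r)\le\sqrt\lambda\,\delta_j(r)\ \text{ in (G)},\qquad \delta_j(\lambda r)\le\lambda\,\delta_j(r)\ \text{ in (I)}.\tag{2}$$

Fix vectors $\phi_1,\dots,\phi_M$ in the dual unit ball such that
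$$\|x\|\le2\max_m\langle\phi_m,x\rangle\ \text{ for all }x,\qquad\text{and let}\quad J=\max\{1,\lceil\log_2\log M\rceil\}.\tag{3}$$
A $1/2$-net of the dual ball gives $M\le5^d$, so we can always take $J=O(\log 2d)$. For the sup-norm, $M=2d$ suffices.

**Estimation Challenges.** Classical upper bounds select a point of a net by pairwise tests. They need closeness in loss and closeness in $D$ to be comparable, which fails for a general norm. Alternatively, one can estimate each $\langle\phi_m,T(\theta)\rangle$ by the scalar theory. In (G) this gives $\mathcal R\lesssim\sqrt{\log M}\,\delta_0$, which may lose a factor $\sqrt d$. Moreover, the scalar theory depends on $K$ only through $K-K$. For vector targets, that reduction can itself lose a power of $d$.

**Example 1.** Let $u_1,\dots,u_L$ be a $1/2$-net of the unit sphere of $\mathbb R^d$, multiplied by $\sqrt d$. For $\lambda$ in the probability simplex, let $C_\lambda=\sum_i\lambda_i[-u_i,u_i]$. Take $K=\{(L\sqrt d\,\lambda,z):z\in C_\lambda\}$ and $A=I$, and estimate $z$ in Euclidean loss.

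Projecting the first block onto the scaled simplex gives $\hat\lambda$ with $\mathbb E\|\hat\lambda-\lambda\|_1\le d^{-1/2}$. So $z$ is within expected distance one of $C_{\hat\lambda}$. That set has Gaussian width at most $\sqrt d$, and projecting the second block onto it has risk $O(d^{1/4})$. In contrast, $(K-K)/2$ contains $\{0\}\times[-1/2,1/2]^d$, so its minimax risk is at least of order $\sqrt d$. A sharp bound must therefore use the geometry of $K$ near the unknown parameter.

## 3 Iterated Perturbation and Filtering

This section describes the argument; Appendices B and C give the proofs. By the minimax theorem, it suffices to bound the Bayes risk of every finitely supported prior on $K$.

We view the data as pieces $X_1,\dots,X_N$ that are independent given $\theta$. In (I), $N=n$. In (G), we create the pieces by injecting noise:
$$X_k=Y+\sqrt N(\zeta_k-\bar\zeta),\qquad \zeta_1,\dots,\zeta_N\ \text{i.i.d. }N(0,I_n).\tag{4}$$
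Given $\theta$, these vectors are independent with law $N(A\theta,NI_n)$, and their average is $Y$. Let $\mathcal F_k=\sigma(X_1,\dots,X_k)$. In (G), choosing $k$ amounts to choosing how much injected noise to retain.

**Step 1: Perturbation.** A *label* is a discrete random variable $Z$ that the statistician does not observe. It plays the role of $m^*$. Each possible value of the label gives a perturbed estimate, to be compared with the unperturbed one:
$$\hat\theta_k^{[m]}=\mathbb E[\theta\mid\mathcal F_k,Z=m],\qquad\hat\theta_k=\mathbb E[\theta\mid\mathcal F_k].$$
All these estimates lie in $K$, by convexity. The one with $m=Z$ is the oracle.

The data cannot reveal more about $Z$ than its entropy $H(Z)$. Lemma 5 deduces that, for a typical $k$, the oracle lies within divergence $O(H(Z))$ of $\hat\theta_k$. This is our filtering radius.

**Step 2: Filtering.** Suppose $H(Z)$ is of order $2^{j+1}$. We keep the perturbed estimates inside the filtering radius. Since we bound an expected loss, those outside are pulled back toward $\hat\theta_k$ and not discarded. The list now lies in one divergence ball. By (1), it merges into fewer than $M_j$ clusters whose radius in the loss is $\delta_j(r)$, where $r$ is the filtering radius. The oracle's cluster, together with its shrinkage factor, is a new label with about half the entropy (Lemma 6).

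**Iteration.** Repeating the two steps shortens the list until one estimate is left. Done directly, each round can double the error, because a conditional mean is only within a factor two of the best estimate in a general norm. With a few long rounds, this still proves the first part of Theorem 4.

To avoid the doubling, draw $\theta'$ from the posterior. In (G) we have $A\theta'=Y-\xi'$, where $\xi'$ is a simulated noise with the same marginal law as $\xi$. Take as the first label the index $m$ for which $\phi_m$ best detects $T(\theta)-T(\theta')$. We filter the estimates of $\theta$ and $\theta'$ together, and average the functionals within each cluster. Averages remain in the dual unit ball, so the errors of successive rounds add. The final functional depends only on the data, and therefore cannot distinguish $\theta$ from $\theta'$ (Lemma 7).

## 4 Theoretical Justification: Gaussian Models

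The next theorem needs no condition on $K$ other than convexity, and no condition on $A$, $T$ or the norm.

**Theorem 1.** *In model (G),*
$$\frac{\delta^*}{16}\le\mathcal R\le384\Big(\sum_{j=0}^{J-1}\delta_j^{2/3}\Big)^{3/2}\le384\,J^{3/2}\delta^*.$$
*If $K$ has a center of symmetry, then also*
$$\mathcal R\le56\sum_{j=0}^{J-1}\delta_j\le56\,J\delta^*.$$

In the sequence model, this gives the rate over every convex set in every $\ell_p$ loss within a factor $O(\log^{3/2}n)$, uniformly in $p$. For $p=\infty$ the factor is $O((\log\log n)^{3/2})$. The two sides match up to a constant when $d$ is bounded, and also when the $\delta_j$ decay geometrically on both sides of their maximum.

**Corollary 2.** *Let $U$ be any of the upper bounds in Theorem 1 that applies. There is a randomized estimator such that, for every $\theta\in K$ and every integer $k\ge1$,*
$$\mathbb P_\theta\big(\|\hat T-T(\theta)\|>136\sqrt k\,U\big)\le2e^{-k}.$$

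Integrating the tail extends Theorem 1 to squared loss and to every higher power. The corollary also supplies confidence balls whose coverage is uniform over $K$.

**Optimality.** Neykov's formula for Euclidean loss has no logarithmic factor. The next result shows that its analogue fails for every other finite $p$.

**Theorem 3.** *For every $p\in[1,\infty)\setminus\{2\}$, there are $c_p>0$ and linear subspaces $K\subset\mathbb R^n$, with $n\to\infty$, such that in the sequence model with $\ell_p$ loss,*
$$0<\delta^*<\infty\qquad\text{and}\qquad\mathcal R\ge c_p(\log n)^{1/p}\,\delta^*.$$

Taking $p=1$ shows that the factor $J$ for symmetric sets is sharp. The proof also shows that it is sharp for sup-norm losses with a general $T$.

## 5 Theoretical Justification: General Convex Families

In model (I), the target may be a vector of moments, a discretized density or distribution function, or a linear function of a mixing measure.

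**Theorem 4.** *In model (I), let $S=\big\lceil\sqrt{\log_2(d\log 3n)}\,\big\rceil$. Then*
$$\frac{\delta^*}{64}\le\mathcal R\le13\,S\,4^S\,\delta^*.$$
*Suppose in addition that some $\theta_0\in K$ satisfies $\theta\le B\theta_0$ for all $\theta\in K$. Then, for a universal constant $C$,*
$$\mathcal R\le C\,J^2\log(2B)\,\delta^*.$$

Consequently, for a linear target on a convex model, no lower-bound technique can improve on a local packing by a power of $d\log n$. This includes mixtures of hypotheses and moment matching.

## 6 Conclusion and Discussions

Local packings determine the minimax risk of a linear target over a convex model, in every norm, up to the factors above. Convexity is essential. For the sum of the coordinates of an $s$-sparse Gaussian mean with $s\le\sqrt n$, one has $\delta^*=O(\sqrt s)$, while the risk is at least of order $s$ (Collier, Comminges and Tsybakov, 2017).

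Three points remain open. First, for nonsymmetric sets in (G), the worst ratio $\mathcal R/\delta^*$ lies between $\log d$ and $\log^{3/2}d$, and we do not know its order. Second, we do not know whether a polylogarithmic factor holds in (I) without the condition $\theta\le B\theta_0$. Third, our estimators come from the minimax theorem, and we make no claim about their computation.

## Appendix A Related Literature

### A.1 Minimax rates over general convex models

Neykov's theorem has been extended to star-shaped sets (Prasadan and Neykov, 2024) and exponential families (Li, Yi and Neykov, 2025). It has efficient versions for special bodies (Neykov, 2025, 2026). These works retain the Euclidean loss. Juditsky and Nemirovski (2009) and Polyanskiy and Wu (2019) give broad versions of the scalar theory.

For vector targets and other norms, the closest results are those of Juditsky and Nemirovski (2018, 2020). They obtain efficient estimators that are optimal up to logarithms when both the constraint and the dual ball are spectratopes. Ma and Wu (2015) treat matrix problems under unitarily invariant norms. Chen et al. (2024) bound the sample complexity of interactive problems over convex classes, with a gap of up to a log-covering number. When $K$ is the whole space and $A=I$, the symmetric bound in Theorem 1 also follows from Dudley's inequality and the entropy duality of Tomczak-Jaegermann (1987).

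### A.2 Origins of the techniques

The idea of a list with an unidentifiable oracle comes from Zheng, Bonvini and Guo (2025), who also filter around the unperturbed estimate. They draw perturbations at random and filter once, using a model-specific bound on the bias. We index perturbations by a label and filter repeatedly.

Selecting a good sample size by the chain rule appears in Yang and Barron (1999). Related arguments are correlation rounding (Raghavendra and Tan, 2012) and its Gaussian form (El Alaoui and Montanari, 2022). Bounds on conditional means by information are in Russo and Zou (2016), and Asadi, Abbe and Verdú (2018) combine such bounds with chaining. Comparing two posterior draws is the standard replica device. Our contribution is the recursion of Lemma 7, whose clusters are rebuilt around a new data-dependent center in every round.

## Appendix B Proofs

### B.1 Preliminaries and notation

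Entropy $H$ and mutual information $I$ are in nats. We use three standard facts.

**(F1)** In a dominated model with loss $\|\hat T-T(\theta)\|$ on $\mathbb R^d$, the minimax risk is the supremum of the Bayes risks of finitely supported priors (Le Cam, 1986, Chapter 2; Strasser, 1985). Randomization does not help, by Jensen's inequality.

**(F2)** If $\mathbb E_Q e^{\langle u,W-\mathbb E_QW\rangle}\le e^{s|u|^2/2}$ for all $u$, then $|\mathbb E_PW-\mathbb E_QW|^2\le2s\,\mathrm{KL}(P\|Q)$ for all $P$. This follows from the Donsker–Varadhan inequality.

**(F3)** Let $h^2(x,c)=\int(\sqrt x-\sqrt c)^2$. Then $h^2\le\mathrm{KL}$, and both are jointly convex. If $x\le Vc$, then $\mathrm{KL}(x\|c)\le(2+\log V)h^2(x,c)$ (Birgé, 1983; Yang and Barron, 1999).

In (I) we also use the divergence $D_h=nh^2$. For any of our three divergences, $\delta_j^D(r)$ denotes (1) computed with $D$.

Fix a finitely supported prior and draw $\theta$ from it. In (G), let $\Delta$ be the Euclidean diameter of the image of its support under $A$. Take $N\ge\max\{\Delta^2/4,2J\}$ in (4). Given $\mathcal F_N$, let $\theta'$ be an independent draw from the posterior, and put $v=T(\theta)-T(\theta')$. Then:

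- $(\theta',X_1,\dots,X_N)$ has the same law as $(\theta,X_1,\dots,X_N)$;
- $\mathbb E[v\mid\mathcal F_N]=0$;
- the Bayes risk is at most $\mathbb E\|v\|$.

The proofs rest on four lemmas, which are proved in Appendix C.

**Lemma 5 (filtering radius).** *Let $Z$ be a discrete random variable, which may depend on $\theta$, $\theta'$ and all the data. Put $a_k=\mathbb E[\theta\mid\mathcal F_k,Z]$ and $c_k=\mathbb E[\theta\mid\mathcal F_k]$.*

*(a) If $D$ is the divergence of (G), or $D=D_h$ in (I), then*
$$\frac1N\sum_{k=0}^{N-1}\mathbb E D(a_k,c_k)\le12H(Z).$$
*The same holds with $\theta'$ in place of $\theta$.*

*(b) In (I) with $D=n\,\mathrm{KL}$, if $Z$ is a function of $(\theta,X_1,\dots,X_{k_0})$, then*
$$\frac1N\sum_{k=k_0}^{N-1}\mathbb E D(a_k,c_k)\le H(Z).$$

**Lemma 6 (filtering).** *Let $w$ take finitely many values in $K$, let $\mathcal F$ be a $\sigma$-field, and let $Z$ be discrete. Put $a=\mathbb E[w\mid\mathcal F,Z]$ and $c=\mathbb E[w\mid\mathcal F]$. Suppose $\mathbb ED(a,c)\le r$, where $r>0$. For each $j\ge0$ there are a discrete $\sigma(\mathcal F,Z)$-measurable $Z'$ and a $\sigma(\mathcal F,Z')$-measurable $b\in\mathbb R^d$ such that*
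$$H(Z')\le3\cdot2^j,\qquad\mathbb E\|T(a)-b\|\le2\delta^D_j(r).$$
*For $j=0$, one can take $Z'$ constant.*

Call nonempty sets $I_{J-1},\dots,I_0\subset\{0,\dots,N-1\}$ *ordered blocks* if $\max I_{j+1}\le\min I_j$ for every $j$. Write $t_j=|I_j|/N$.

There always exist $J$ ordered blocks with every $t_j\ge1/(2J)$. If $N\ge J$, take consecutive blocks of size $\lfloor N/J\rfloor$. Otherwise, take every block to be $\{0\}$.

**Lemma 7 (iteration).** *For $D$ as in Lemma 5(a) and any ordered blocks,*
$$\mathbb E\|v\|\le16\sum_{j=0}^{J-1}\delta_j^D\big(288\cdot2^j/t_j\big).$$

**Lemma 8 (Fano's bound).** *Suppose $M_j$ parameters in $K$ have targets at pairwise distance at least $s$. Suppose also that their data laws $P_i$ satisfy $\mathrm{KL}(P_i\|Q)\le2^j/8$ for a common $Q$. Then $\mathcal R\ge s/8$.*

### B.2 Proof of Theorem 1

*Lower bound.* Take points as in (1) with $r=2^j$, and replace each $x_i$ by $(x_i+c)/2$. The separation is halved, and the Kullback–Leibler divergences from the law at $c$ are at most $2^j/8$. Lemma 8 gives $\mathcal R\ge\delta_j/16$. For the upper bounds we may therefore assume $\delta^*<\infty$.

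*General convex sets.* Put $\Sigma=\sum_{j<J}\delta_j^{2/3}$. If $\Sigma=0$, then (2) and Lemma 7 give $\mathbb E\|v\|=0$. Otherwise take consecutive blocks of sizes
$$|I_j|=\max\big\{1,\lceil N\delta_j^{2/3}/(2\Sigma)\rceil\big\}.$$
Their total size is at most $N/2+J\le N$. Lemma 7 and (2) give
$$\mathbb E\|v\|\le16\sqrt{288}\sum_{j<J}\frac{\delta_j}{\sqrt{t_j}}\le16\sqrt{576}\,\Sigma^{1/2}\sum_{j<J}\delta_j^{2/3}=384\,\Sigma^{3/2}.$$
The prior was arbitrary, so (F1) completes this case.

*Symmetric sets.* After translations, $K=-K$ and $T$ is linear. Then $w=(\theta-\theta')/2$ lies in $K$ and has mean zero. Both $\xi=Y-A\theta$ and $\xi'=Y-A\theta'$ are standard normal, and $Aw=(\xi'-\xi)/2$.

For any discrete $Z$, (F2) gives $\mathbb E|\mathbb E[\xi\mid Z]|^2\le2I(Z;\xi)\le2H(Z)$, and likewise for $\xi'$. Hence
$$\mathbb ED\big(\mathbb E[w\mid Z],0\big)\le2H(Z).\tag{5}$$

Let $Z_J$ be an index maximizing $\langle\phi_m,T(w)\rangle$, and let $\psi_J=\phi_{Z_J}$. Then $H(Z_J)\le2^J$.

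Suppose $H(Z_{j+1})\le3\cdot2^{j+1}$, and $\psi_{j+1}$ is a function of $Z_{j+1}$ with values in the dual unit ball. By (5), Lemma 6 applies with trivial $\mathcal F$ and $r=12\cdot2^j$. It yields $Z_j$ and $b$. Put $\psi_j=\mathbb E[\psi_{j+1}\mid Z_j]$ and $a=\mathbb E[w\mid Z_{j+1}]$. Since $Z_j$ is a function of $Z_{j+1}$, and $b$ is a function of $Z_j$,
$$\mathbb E\langle\psi_{j+1}-\psi_j,T(w)\rangle=\mathbb E\langle\psi_{j+1}-\psi_j,T(a)-b\rangle\le4\delta_j(12\cdot2^j)\le4\sqrt{12}\,\delta_j .$$
The last functional $\psi_0$ is constant, so $\mathbb E\langle\psi_0,T(w)\rangle=0$. Summing over $j$ and using (3),
$$\mathbb E\|v\|\le4\,\mathbb E\langle\psi_J,T(w)\rangle\le16\sqrt{12}\sum_{j<J}\delta_j\le56\sum_{j<J}\delta_j .$$
Apply (F1) again. ∎

### B.3 Proof of Corollary 2

If $U=0$, then $\delta_0=0$, so $T$ is constant on $K$. Assume $0<U<\infty$, and fix $k$.

Use (4) to create $8k$ pieces. Each is an instance of (G) with design $A/\sqrt{8k}$. By (2), its local packing bounds are at most $\sqrt{8k}\,\delta_j$. Theorem 1 therefore gives an estimate from each piece with risk at most $2\sqrt{8k}\,U$.

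Put $s_k=8\sqrt{8k}\,U$. These estimates are independent, and each is within $s_k$ of $T(\theta)$ with probability at least $3/4$. By Hoeffding's inequality, more than half are this close, except with probability $e^{-k}$.

Select the first estimate that has more than half of the estimates within $2s_k$ of it. If there is none, select the first estimate. Let $B_k$ be the closed ball of radius $3s_k$ around the selection. Two majorities intersect, so $\mathbb P_\theta(T(\theta)\notin B_k)\le e^{-k}$.

Construct $B_k$ for every $k$. Let $\hat k$ be the least $k$ for which $\bigcap_{k'\ge k}B_{k'}$ is nonempty; it is finite almost surely by the Borel–Cantelli lemma. Let $\hat T$ be the point of least Euclidean norm in that intersection.

With probability at least $1-2e^{-k}$, all $B_{k'}$ with $k'\ge k$ contain $T(\theta)$. Then $\hat k\le k$, so $\hat T\in B_k$. The error is thus at most $6s_k\le136\sqrt k\,U$. ∎

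### B.4 Proof of Theorem 3

*A weighted norm.* Fix an integer $b\ge1$. For $y=(y_1,\dots,y_b)$ with $y_j\in\mathbb R^{2^j}$, define
$$\|y\|_\star=\Big(\sum_{j=1}^b2^{-j}\|y_j\|_p^p\Big)^{1/p}.$$
Observe $y+\xi$ with no constraint on $y$, and use this norm as the loss. Under a standard normal prior, two posterior draws differ by a standard normal vector. The triangle inequality and Jensen's inequality give
$$\mathcal R\ge\tfrac12\mathbb E\|\xi\|_\star\ge\tfrac12\sqrt{2/\pi}\;b^{1/p}.\tag{6}$$

*Its local packings.* We show that $\delta_i\le C_p$ for all $i$ and $b$. Put $L=2^i$. By translation, it suffices to consider the ball $|y|^2\le L$.

Let $g(\lambda)=\log\sum_{z\in\mathbb Z}e^{-\lambda z^2}$. Set $\lambda_t=\kappa2^t$ for $t\le0$, and $\lambda_t=\kappa(1+t)$ for $t>0$. We have $g(\lambda)\le\log(1+\sqrt{\pi/\lambda})$ for all $\lambda$, and $g(\lambda)\le3e^{-\lambda}$ for $\lambda\ge2$. So $\sum_{t\in\mathbb Z}2^tg(\lambda_t)$ is finite for $\kappa\ge2$, and tends to zero as $\kappa\to\infty$. Fix $\kappa$ so that this sum is at most $1/4$.

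For block $j$, put $t=j-i$ and $\eta_t=2\sqrt{\lambda_t}$. Round each coordinate of $y_j$ toward zero to a multiple of $\eta_t$, obtaining $\eta_tz_j$ with $z_j$ an integer vector. Then $\sum_j\lambda_{j-i}|z_j|^2\le L/4$. The number of such integer vectors is at most
$$\exp\Big(L/4+\sum_j2^jg(\lambda_{j-i})\Big)\le e^{L/2}<M_i .$$
Hence any $M_i$ points of the ball include two with the same rounding.

The rounding error $e_j$ in block $j$ satisfies $\|e_j\|_\infty\le\eta_t$ and $|e_j|^2\le L$. Therefore
$$2^{-j}\|e_j\|_p^p\le\begin{cases}\eta_t^p,&t\le0,\\ 2^{-t}\eta_t^{p-2},&t>0,\ p\ge2,\\ 2^{-tp/2},&t>0,\ p<2.\end{cases}$$
These bounds are summable over $t\in\mathbb Z$. Thus $\delta_i\le C_p$.

*Embedding in $\ell_p$.* Repeat each coordinate of $y_j$ exactly $n_j$ times and multiply it by $n_j^{-1/2}$. This is a Euclidean isometry onto a subspace $K\subset\mathbb R^n$. The $p$th power of the $\ell_p$ norm of the image is $\sum_jn_j^{1-p/2}\|y_j\|_p^p$. Choose
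$$n_j=\lceil2^{2j/(p-2)}\rceil\ \text{ if }p>2,\qquad n_j=\lceil2^{2(b-j)/(2-p)}\rceil\ \text{ if }p<2.$$
Up to factors depending only on $p$, the $\ell_p$ norm is then a fixed multiple of $\|\cdot\|_\star$, and $\log n$ is of order $b$. The noise orthogonal to $K$ carries no information. The argument for (6) applies to estimators with values anywhere in $\mathbb R^n$. Hence $\mathcal R/\delta^*\ge c_p(\log n)^{1/p}$.

Finally, for $p=1$, the norm $\|\cdot\|_\star$ is a maximum of $d\le2^{2^{b+1}}$ linear functionals. Taking these as the coordinates of $T$ gives a sup-norm problem with $\mathcal R/\delta^*\gtrsim\log\log d$. ∎

### B.5 Proof of Theorem 4

*Lower bound.* Take points as in (1) with $r=2^j$, and replace each $x_i$ by $c+(x_i-c)/8$. Convexity of KL and Lemma 8 give $\mathcal R\ge\delta_j/64$. Assume from now on that $\delta^*<\infty$.

*General families.* For $x,y\in K$, both points have divergence at most $n$ from $(x+y)/2$. By (2), $T(K)$ has diameter at most $n\delta^*$. So $T(K)$ is covered by $(3n)^d$ balls of radius $\delta^*$.

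Let $Z_S$ be the index of the first ball containing $T(\theta)$, and let $b_S$ be its center. Then $H(Z_S)\le2^{S^2}$. Set $k_S=0$, and take $S$ ordered blocks with $t_i\ge1/(2S)$.

For $i=S-1,\dots,0$, we construct $k_i\in I_i$, $Z_i$ and $b_i$ with three properties:

- $Z_i$ is a function of $(\theta,X_1,\dots,X_{k_i})$;
- $H(Z_i)\le3\cdot2^{iS}$;
- $b_i$ is $\sigma(\mathcal F_{k_i},Z_i)$-measurable.

Write $\rho_i=\mathbb E\|T(\theta)-b_i\|$, so that $\rho_S\le\delta^*$.

Apply Lemma 5(b) to $Z_{i+1}$. It gives $k_i\in I_i$ such that $a=a_{k_i}$ and $c=c_{k_i}$ satisfy
$$\mathbb ED(a,c)\le2S\,H(Z_{i+1})\le6S2^S\cdot2^{iS}.$$
Lemma 6 at level $j=iS$, together with (2), yields $Z_i$ and $b_i$ with $\mathbb E\|T(a)-b_i\|\le12S2^S\delta^*$.

Since $b_{i+1}$ is $\sigma(\mathcal F_{k_i},Z_{i+1})$-measurable, Jensen's inequality gives $\mathbb E\|T(a)-b_{i+1}\|\le\rho_{i+1}$. By the triangle inequality,
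$$\rho_i\le2\rho_{i+1}+12S2^S\delta^* .$$
Thus $\rho_0\le13S4^S\delta^*$. The label $Z_0$ is constant, so $b_0$ is an estimator. Apply (F1).

*Bounded families.* Put $\beta=1+\frac12\log(B+1)$. For $x,c\in K$, let $\tilde x=(x+\theta_0)/2$ and $\tilde c=(c+\theta_0)/2$. Then $\tilde x\le(B+1)\tilde c$, so (F3) gives $\mathrm{KL}(\tilde x\|\tilde c)\le\beta h^2(x,c)$. This map halves distances between targets. Hence
$$\delta_j^{D_h}(r)\le2\delta_j(\beta r).$$
Apply Lemma 7 with $D=D_h$ and $t_j\ge1/(2J)$, and then use (2):
$$\mathbb E\|v\|\le32\sum_{j<J}\delta_j(576\beta J\,2^j)\le32\cdot576\,\beta J^2\delta^*.$$
Since $B\ge1$, we have $\beta=O(\log2B)$. Apply (F1). ∎

## Appendix C Auxiliary Lemmas

### C.1 Proof of Lemma 5

Put $\alpha_k=I(Z;X_{k+1}\mid\mathcal F_k)$ and $\gamma_k=I(Z;X_{k+1}\mid\mathcal F_k,\theta)$. By the chain rule,
$$\sum_k\alpha_k\le H(Z),\qquad\sum_k\gamma_k\le H(Z).\tag{7}$$

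*Model (G).* Given $\mathcal F_k$, the vector $X_{k+1}$ has mean $Ac_k$. It is the sum of $A\theta$ and an independent $N(0,NI_n)$ vector. By Hoeffding's lemma, it satisfies the hypothesis of (F2) with $s=N+\Delta^2/4\le2N$. Writing $u_k=\mathbb E[X_{k+1}\mid\mathcal F_k,Z]$, we obtain
$$\mathbb E|u_k-Ac_k|^2\le4N\alpha_k .$$
Given $(\mathcal F_k,\theta)$, the law of $X_{k+1}$ is $N(A\theta,NI_n)$. So Jensen's inequality and (F2) give
$$\mathbb E|u_k-Aa_k|^2\le\mathbb E\big|\mathbb E[X_{k+1}\mid\mathcal F_k,Z,\theta]-A\theta\big|^2\le2N\gamma_k .$$
Therefore $\mathbb ED(a_k,c_k)\le N(8\alpha_k+4\gamma_k)$, and (7) proves (a).

*Model (I).* Let $q_k$ be the conditional density of $X_{k+1}$ given $(\mathcal F_k,Z)$. Let $s_k$ be its conditional density given $(\mathcal F_k,Z,\theta)$. When $Z$ is dropped from the conditioning, these densities become $c_k$ and $\theta$. Hence
$$\mathbb E\,\mathrm{KL}(q_k\|c_k)=\alpha_k,\qquad\mathbb E\,\mathrm{KL}(s_k\|\theta)=\gamma_k .$$
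The pair $(q_k,a_k)$ is the conditional mean of $(s_k,\theta)$ given $(\mathcal F_k,Z)$. Joint convexity gives $\mathbb E\,\mathrm{KL}(q_k\|a_k)\le\gamma_k$. By (F3) and the triangle inequality for $h$,
$$\mathbb Eh^2(a_k,c_k)\le2\alpha_k+2\gamma_k .$$
Together with (7), this proves (a).

In both models, the argument uses only the joint law of $\theta$ and the data, and it allows any $Z$. It therefore applies to $\theta'$ as well.

Under the hypothesis of (b), $s_k=\theta$ for all $k\ge k_0$. So $q_k=a_k$ and $\mathbb E\,\mathrm{KL}(a_k\|c_k)=\alpha_k$. Now use (7). ∎

### C.2 Proof of Lemma 6

We may assume $\delta^D_j(r)<\infty$. Number the values of $Z$ as $1,2,\dots$, and put
$$a^{[m]}=\frac{\mathbb E[w\mathbf 1\{Z=m\}\mid\mathcal F]}{\mathbb P(Z=m\mid\mathcal F)},$$
with $a^{[m]}=c$ when the denominator vanishes. These are $\mathcal F$-measurable points of $K$, and $a=a^{[Z]}$. Each $D(a^{[m]},c)$ is finite almost surely, because $\mathbb ED(a,c)<\infty$. Define
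$$\ell_m=\max\{1,\lceil D(a^{[m]},c)/r\rceil\},\qquad\tilde a^{[m]}=c+\frac{a^{[m]}-c}{\ell_m}.$$
The function $D(\cdot,c)$ is convex and vanishes at $c$. Hence $\tilde a^{[m]}\in K$ and $D(\tilde a^{[m]},c)\le r$. Also $\mathbb E\ell_Z\le2$.

If $j=0$, then (1) gives $\|T(\tilde a^{[m]})-T(c)\|\le\delta_0^D(r)$. So $b=T(c)$ satisfies the claim, with $Z'$ constant.

For $j\ge1$, scan the points $T(\tilde a^{[m]})$ in order. Assign each to the first existing representative within distance $\delta_j^D(r)$. If there is none, make it a new representative. The procedure is $\mathcal F$-measurable, and by (1) it creates fewer than $M_j$ representatives.

Let $i(m)$ be the number of the representative assigned to $m$, and let $y_{i(m)}$ be that representative. Set
$$Z'=(\ell_Z,i(Z)),\qquad b=T(c)+\ell_Z\big(y_{i(Z)}-T(c)\big).$$
Since $T$ is affine, $\|T(a)-b\|\le\ell_Z\delta_j^D(r)$, which proves the error bound.

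Comparing the law of $\ell_Z$ with the weights $2^{-\ell}$ gives $H(\ell_Z)\le\mathbb E\ell_Z\log2\le2\log2$. Thus $H(Z')\le(2^j+2)\log2\le3\cdot2^j$. ∎

### C.3 Proof of Lemma 7

Let $Z_J$ be the first index maximizing $\langle\phi_m,v\rangle$. Put $\psi_J=\phi_{Z_J}$ and $k_J=0$. By (3),
$$\mathbb E\|v\|\le2\,\mathbb E\langle\psi_J,v\rangle,\qquad H(Z_J)\le2^J.$$

For $j=J-1,\dots,0$, we construct $k_j\in I_j$, a label $Z_j$ and a vector $\psi_j$ with the following properties, which also hold for $j=J$:

- $H(Z_j)\le6\cdot2^j$;
- $\psi_j$ lies in the dual unit ball;
- $\psi_j$ is $\sigma(\mathcal F_{k_j},Z_j)$-measurable.

*Perturbation.* Apply Lemma 5(a) with the label $Z_{j+1}$ to both $\theta$ and $\theta'$, and add the two bounds. The sum is at most $24H(Z_{j+1})\le288\cdot2^j$. So there is $k_j\in I_j$ such that
$$\mathbb ED(a,c)+\mathbb ED(a',c)\le r_j:=288\cdot2^j/t_j .$$
Here $\mathcal G=\sigma(\mathcal F_{k_j},Z_{j+1})$, $a=\mathbb E[\theta\mid\mathcal G]$, $a'=\mathbb E[\theta'\mid\mathcal G]$, and $c=\mathbb E[\theta\mid\mathcal F_{k_j}]=\mathbb E[\theta'\mid\mathcal F_{k_j}]$. Since $k_{j+1}\le k_j$, the vector $\psi_{j+1}$ is $\mathcal G$-measurable.

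*Filtering.* Apply Lemma 6 at level $j$, with $\mathcal F=\mathcal F_{k_j}$, once to $\theta$ and once to $\theta'$. Let $Z_j$ be the pair of new labels, and let $b,b'$ be the two approximations. Then $H(Z_j)\le6\cdot2^j$, and $\mathcal G'=\sigma(\mathcal F_{k_j},Z_j)$ is contained in $\mathcal G$. Define
$$\psi_j=\mathbb E[\psi_{j+1}\mid\mathcal G'].$$
This vector lies in the dual unit ball, so the three properties hold.

*The cost of one round.* The difference $\psi_{j+1}-\psi_j$ is $\mathcal G$-measurable and has dual norm at most two. Its conditional mean given $\mathcal G'$ is zero, and $b-b'$ is $\mathcal G'$-measurable. Therefore
$$\begin{aligned}\mathbb E\langle\psi_{j+1}-\psi_j,v\rangle&=\mathbb E\langle\psi_{j+1}-\psi_j,\;T(a)-T(a')\rangle\\&=\mathbb E\big\langle\psi_{j+1}-\psi_j,\;(T(a)-b)-(T(a')-b')\big\rangle\\&\le8\,\delta_j^D(r_j).\end{aligned}$$

*The last round.* The label $Z_0$ is constant, so $\psi_0$ is $\mathcal F_N$-measurable. Since $\mathbb E[v\mid\mathcal F_N]=0$, we have $\mathbb E\langle\psi_0,v\rangle=0$. Summing over the rounds gives
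$$\mathbb E\|v\|\le2\,\mathbb E\langle\psi_J,v\rangle\le16\sum_{j<J}\delta_j^D(r_j).\qquad∎$$

### C.4 Proof of Lemma 8

Draw the index uniformly from the $M_j$ parameters. For $j\ge1$, Fano's inequality shows that every test errs with probability at least
$$1-\frac{2^j/8+\log2}{2^j\log2}\ge\frac14 .$$
For $j=0$, Pinsker's inequality puts each of the two laws within total variation $1/4$ of $Q$. The error probability is again at least $1/4$.

Given an estimator, test by selecting the nearest target. Whenever this test errs, the loss is at least $s/2$. Hence $\mathcal R\ge s/8$. ∎
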